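\documentclass[10pt,aps,prl,twocolumn]{revtex4-1}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{The peaks of one static deflection give the low spectrum of a randomly pinned plate}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The deflection $u$ of a uniformly loaded plate, known as its \emph{localization landscape}, has been observed to give the first resonances through the approximate rule $\omega\simeq1.27/\sqrt{\max u}$. We prove that this rule becomes exact at the bottom of the spectrum of a plate of any outline held by randomly placed pins. The $k$-th eigenfrequency times the square root of the $k$-th highest peak of $u$ tends to $1.2769\ldots$, simultaneously for all $k$ that are small compared with the number of pins. Nearly all of these peaks also carry a series of localized overtones, whose shapes and frequencies follow from the peak height alone. The proof rests on a sharp isoperimetric inequality: among all clamped or pinned plates of a given area, the disk has the largest peak deflection. No positivity of the Green function is assumed.
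\end{abstract}

\maketitle

Disorder can trap a wave in a small part of the medium that carries it~\cite{Anderson}. Thin plates are especially prone to this effect, since a few clamped points suffice to confine their flexural modes~\cite{FM09,LQW}. The landscape theory of Filoche and Mayboroda~\cite{FM12} locates such modes from the solution $u$ of a single static problem. Lefebvre \emph{et al.}~\cite{Lefebvre} measured $u$ as the deflection of a plate under uniform pressure. They proposed that a peak of height $M$ signals a mode of frequency
\begin{equation}\label{rule}
\omega\simeq1.27/\sqrt M ,
\end{equation}
and confirmed this on four modes. They left open the modes with several bumps. Their identification of the deflection with the landscape also assumes that the Green function is nearly positive.

Rigorous work has since concentrated on Schr\"odinger operators, whose Green function is positive. There the landscape determines the eigenvalue counting function up to constants~\cite{DFM,BFS}, and computations support a rule like Eq.~\ref{rule} between the $k$-th eigenvalue and the $k$-th peak~\cite{ADFJM}. An exact constant has been proved for the ground state of one-dimensional Anderson models~\cite{CWZ,SM}. S\'anchez-Mendoza~\cite{SM} conjectured that in every dimension the constant is that of the ball, and proved one of the two inequalities. We know of no such result for plates. In this Letter we prove that Eq.~\ref{rule} is asymptotically exact for a randomly pinned plate, for a number of modes proportional to the number of pins, and we extend it to vibrations with several bumps. All statements concern the signed deflection, which is the measured quantity. The proofs are in the Supplemental Information below.

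We describe the plate by an open set $\Omega\subset\R^2$ of finite area $|\Omega|$. Its complement contains the frame and all clamped regions, lines and points. In the Kirchhoff--Love model, the modes and the landscape solve
\begin{equation}\label{model}
\Delta^2W_k=\omega_k^2W_k,\qquad \Delta^2u=1,\qquad W_k,u\in H^2_0(\Omega),
\end{equation}
with $0<\omega_1\le\omega_2\le\cdots$. An isolated point of the complement is a \emph{pin}: it fixes the displacement and leaves the slope free. We have set the material constant to one, because the product $\omega\sqrt u$ depends neither on it nor on the unit of length.

A clamped disk of radius $R$ has $u=(R^2-r^2)^2/64$ and $\omega_1=\gamma^2/R^2$, where $\gamma=3.1962\ldots$ is the first positive zero of $J_0I_1+J_1I_0$. Hence
\begin{equation}
\omega_1\sqrt{\max u}=\gamma^2/8=1.2769\ldots
\end{equation}
Other geometries give other values. An infinite clamped strip of unit width has $u=x^2(1-x)^2/24$, and the product is $22.37/\sqrt{384}\approx1.14$. An infinite plate hinged along parallel lines a unit apart has the same deflection on each span. Its lowest mode is $\sin\pi x$, so the product drops to $\pi^2/\sqrt{384}\approx0.50$. For Eq.~\ref{rule} to be exact, the disorder must therefore select one and the same shape for the lowest modes and for the highest peaks.

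Rayleigh's inequality states that the disk has the lowest frequency for a given area~\cite{Nadirashvili,AB,BL}. Our first result is its counterpart for the peak deflection.

\begin{theorem}\label{T1}
Let $\Omega\subset\R^2$ be a nonempty open set of finite area, and let $|u|$ reach its maximum $M$ at $x_0$. Put $R=(64M)^{1/4}$ and $\rho=\operatorname{dist}(x_0,\partial\Omega)$. Then
\begin{equation}\label{stab}
\left(\frac{|\Omega|}{\pi R^2}\right)^3\ge1+\frac1{150}\left(1-\frac{\rho^2}{R^2}\right)_+^3 .
\end{equation}
In particular $\max|u|\le|\Omega|^2/(64\pi^2)$, with equality only for a disk.
\end{theorem}

For membranes, the corresponding bound is a classical consequence of symmetrization~\cite{Talenti}. For plates, Ashbaugh, Bucur, Laugesen and Leylekian~\cite{ABLL} proved that the disk maximizes the \emph{mean} deflection, and Bucur and Laugesen~\cite{BL} proved that it minimizes every clamped quotient $\|\Delta v\|_q/\|v\|_p$. Together these results give $\max|u|\le|\Omega|^2/(32\sqrt3\,\pi^2)$, which is too large by $15\%$. The difficulty is that the peak deflection is not the optimum of an energy. Nor is $u$ monotone in the domain. A new pin at $p$ changes $u(x)$ by $-u(p)G(x,p)/G(p,p)$, and the Green function $G$ can have either sign. Our proof allows for the largest gain that this lever effect could produce. It then shows, with an explicit field of bending moments, that the support nearest to the peak costs more.

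We now add disorder. Let $D$ be any nonempty bounded open set, for instance the plate of Ref.~\cite{Lefebvre}. Let $\Omega$ be $D$ with pins at the points of a Poisson process of intensity $n$. The peaks of $u$ are listed one at a time. At each step, take the highest positive local maximum that lies farther than the pin spacing $n^{-1/2}$ from all those already taken, breaking ties arbitrarily. Call the heights $M_1\ge M_2\ge\cdots$.

\begin{theorem}\label{T2}
For every $\eps>0$ there is $\eta=\eta(\eps,D)>0$ with the following property. For every $n$, with probability at least $1-\eps$, the list has at least $\lfloor\eta n\rfloor$ peaks and
\begin{equation}\label{law}
\Big|\,\omega_k\sqrt{M_k}-\frac{\gamma^2}8\,\Big|\le\eps
\qquad\text{for all }1\le k\le\eta n .
\end{equation}
In the same range, and with relative error at most $\eps$,
\begin{equation}\label{each}
\omega_k\approx\frac{\pi\gamma^2n}{\ln(n/k)},\qquad
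\sqrt{M_k}\approx\frac{\ln(n/k)}{8\pi n}.
\end{equation}
\end{theorem}

The peaks also give spatial information. To a point $x$ with $u(x)>0$ we attach the disk $B(x,R)$ of radius $R=(64\,u(x))^{1/4}$. If this disk were clamped, its frequencies would be
\begin{equation}\label{overtones}
\omega=\frac{\mu}{8\sqrt{u(x)}},\qquad
\frac\mu8\approx1.277,\ 2.658,\ 4.360,\ 4.971,\ \dots
\end{equation}
where $\mu$ runs over the frequencies of the unit disk~\cite{Leissa}. The three overtones listed have one nodal diameter, two nodal diameters and one nodal circle.

For $0<\eps<1$ we call $x$ \emph{$\eps$-resonant} if two conditions hold. First, $B(x,(1-\eps)R)\subset\Omega$. Second, let $\varphi$ be any $L^2$-normalized mode of the clamped disk $B(x,R)$ with $\mu\le1/\eps$, extended by zero, and let $\omega$ be its frequency. Then the orthonormal modes of the whole plate must satisfy
\begin{equation}\label{res}
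\sum_{k:\ |\omega_k-\omega|\le\eps\omega}\Big(\int\varphi\,W_k\Big)^2\ge1-\eps .
\end{equation}
Thus a combination of true modes, all within a narrow band around the predicted frequency, is confined to the predicted disk and has the predicted shape, up to a fraction $\eps$ of the squared norm.

\begin{theorem}\label{T3}
For $0<\eps<1$, the number $\eta$ and the event in Theorem~\ref{T2} can be chosen so that, for every $k\le\eta n$, at least $(1-\eps)k$ of the first $k$ peaks are $\eps$-resonant.
\end{theorem}

The mechanism is the one found by Lifshitz~\cite{Lifshitz} and made rigorous for the Laplacian in Refs.~\cite{DV,Sznitman}. It is also the heuristic behind the conjecture of Ref.~\cite{SM}. A region of area $A$ is free of pins with probability $e^{-nA}$, so a rare event is realized by the smallest region that can produce it. That region is a disk for a low frequency, by Rayleigh's inequality, and a disk for a high peak, by Theorem~\ref{T1}. Brownian motion and the maximum principle, on which the second-order proofs rely, are not available for plates. We replace them by a compactness argument, which works because a planar deflection of finite bending energy is continuous.

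Positivity is never used, and it could not be assumed here. A positive Green function would give $\omega_1^2\max u\ge1$~\cite{FM12}, whereas this product is about $1/4$ for the hinged plate above.

Theorems~\ref{T2} and~\ref{T3} are asymptotic. Their large parameter is $\ln(n/k)$, and our proof gives no explicit value of $\eta$. They do not resolve the spacing between consecutive frequencies, so they do not exclude a mode being shared among peaks of nearly equal height. Within these limits, a sorted list of the peak heights of one static deflection gives the low spectrum of a disordered plate with no adjustable constant. A convergence rate is the natural next question.

\clearpage
\onecolumngrid
\setcounter{equation}{0}
\renewcommand{\theequation}{S\arabic{equation}}

\section*{Supplemental Information}

\subsection*{Notation and known inequalities}

We write $\|\cdot\|$ for the norm of $L^2(\R^2)$ and $E(v)=\int|\nabla^2v|^2$. On $H^2(\R^2)$ one has $E(v)=\int(\Delta v)^2$. Functions in $H^2_0(\Omega)$ are extended by zero. We use three standard facts. Functions in $H^2(\R^2)$ are continuous and vanish at infinity. A bounded sequence in $H^2_{\rm loc}$ has a locally uniformly convergent subsequence. The derivatives $\nabla v$ and $\nabla^2v$ vanish almost everywhere on $\{v=0\}$.

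If $v\in H^2(\R^2)$ and $|\{v\ne0\}|\le A$, then
\begin{equation}\label{known}
E(v)\ge\gamma^4\Big(\frac\pi A\Big)^2\|v\|^2,
\qquad\qquad
\Big(\int v\Big)^2\le\frac{A^3}{192\pi^2}\,E(v).
\end{equation}
For $v\in H_0^2$ of a bounded open set of area at most $A$, the first bound is Rayleigh's inequality~\cite{Nadirashvili,AB} (see Theorem~1 of Ref.~\cite{BL}). The second is the variational form of Theorem~2.1 of Ref.~\cite{ABLL}. In the general case, cover the set where $v$ or the quasi-continuous version of $\nabla v$ is nonzero by an open set $O$ of area at most $A+\delta$. Hedberg's theorem (Theorem~9.1.3 of Ref.~\cite{AH}) states that an $H^2$ function which vanishes outside $O$, and whose gradient vanishes quasi-everywhere outside $O$, is an $H^2$ limit of functions in $C_c^\infty(O)$. Apply Eq.~\ref{known} to these functions, pass to the limit, and let $\delta\to0$.

Limits of pinned plates need not be clamped, since a row of pins can become a hinge. We therefore use a wider class. A \emph{static state} on an open set $\Omega$ of finite area is a function $u\in H^2(\R^2)$ such that
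\[
u=0\ \text{outside }\Omega,\qquad \Delta^2u=1\ \text{in }\Omega,\qquad E(u)\le\int u .
\]
The landscape is a static state. By Eq.~\ref{known}, every static state satisfies
\begin{equation}\label{SV}
E(u)\le|\Omega|^3/(192\pi^2).
\end{equation}

\subsection*{The largest peak deflection}

We prove Theorem~\ref{T1} for every static state. Translate and rescale so that $x_0=0$ and $R=1$, and put $a=|\Omega|/\pi$. If $\rho\ge1$, then $a\ge1$ and Eq.~\ref{stab} holds. Assume from now on that $\rho<1$. We use polar coordinates with $-\pi<\theta\le\pi$, chosen so that the point $p$ at $(r,\theta)=(\rho,\pi)$ is not in $\Omega$. Put
\[
s=r^2,\qquad t=\rho^2,\qquad w=1-t,\qquad L=\ln(1/t),
\]
and write $\av{\cdot}$ for the mean over $\theta$.

\medskip
\emph{Step 1: removing the inscribed disk.} Let $U=64u$, $U_\rho=(t-s)_+^2$ and $V=U-U_\rho$. Both $U$ and $U_\rho$ have bi-Laplacian $64$ in $B(0,\rho)$, so $V$ is biharmonic there. Hence $V$ is orthogonal in energy to $U_\rho\in H^2_0(B(0,\rho))$. Since $E(U_\rho)=64\int U_\rho=64\pi t^3/3$, Eq.~\ref{SV} gives $E(V)\le64\pi(a^3-t^3)/3$. Moreover $|V(0)|\ge1-t^2=w(1+t)$. The function $v=wV/V(0)$ therefore vanishes outside $\Omega$, is biharmonic in $B(0,\rho)$, and satisfies
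\begin{equation}\label{upper}
v(0)=w,\qquad\nabla v(0)=0,\qquad v(p)=0,\qquad
\frac{E(v)}{16\pi}\le\frac{4\,(a^3-t^3)}{3\,(1+t)^2}.
\end{equation}

\emph{Step 2: a field of moments.} We bound $E(v)$ from below by the classical method of complementary energy, applied to the traceless part of the Hessian,
\[
Tv=s\,v_{ss}-\frac{v_{\theta\theta}}{4s}+\frac i2\Big(\frac{v_\theta}r\Big)_r
=\frac{e^{-2i\theta}}4\,(\partial_1+i\partial_2)^2v .
\]
Plancherel's theorem gives $E(v)=16\int|Tv|^2$. For a complex function $\Phi$ that is bounded on $r>\rho$, define
\[
[\Phi]=\frac1\pi\int_{r>\rho}\re\big(\overline\Phi\,Tv\big)
=\int_t^\infty\av{\re(\overline\Phi\,Tv)}\,ds .
\]
Let $f(s)=\av v$, $h(r)=\av{v\cos\theta}/r$ and $\psi(\theta)=\theta-\sin\theta$. Suppose for the moment that $v\in C_c^\infty(\R^2)$. Then
\[
\av{\re Tv}=sf'',\qquad \av{\cos\theta\,\re Tv}=\tfrac14(rh')',\qquad \av{\sin\theta\,\im Tv}=-\tfrac12h' ,
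\]
and integration by parts gives
\begin{align}
[1]&=\int_t^\infty sf''\,ds=f(t)-tf'(t),\label{i1}\\
[s^{-1}-1]&=\int_t^\infty(1-s)f''\,ds=-f(t)-wf'(t),\label{i2}\\
\big[(s^{-1}-1)\cos\theta+\tfrac i2(r^{-1}-1)^2\sin\theta\big]
&=\frac12\int_\rho^\infty\Big\{\frac{1-r^2}{r}(rh')'-\frac{(1-r)^2}{r}h'\Big\}dr
=-h(\rho)-\frac w2h'(\rho),\label{i3}\\
[\,i\rho\psi/r\,]&=-\av{\psi v_\theta}\big|_{r=\rho}=f(t)-\rho h(\rho)-v(p).\label{i4}
\end{align}
The term $v(p)$ arises because $\psi(\pm\pi)=\pm\pi$. The first and last members of each line are continuous on $H^2\cap W^{2,1}$, where $C_c^\infty$ is dense. Our $v$ lies in this space because $|\Omega|<\infty$, so these members are equal for it too.

In $B(0,\rho)$, biharmonicity and Eq.~\ref{upper} give $f=w+\alpha s$ and $h=\beta r^2$ for some constants $\alpha,\beta$. Both functions are $C^1$ across $r=\rho$. The four values in Eqs.~\ref{i1}--\ref{i4} are thus
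\[
w,\qquad -(w+\alpha),\qquad -\beta\rho(\rho+w),\qquad w+\alpha t-\beta\rho^3 .
\]
Put $\tau=1/(\rho+w)\in[\frac45,1]$ and $g(\theta)=1-\tau\cos\theta$. Adding the last three fields with weights $t$, $-t\tau$ and $1$ eliminates $\alpha$ and $\beta$:
\begin{equation}\label{field}
\Phi=t\,(s^{-1}-1)\,g+i\Big\{\frac\rho r\,\psi-\frac{t\tau}2(r^{-1}-1)^2\sin\theta\Big\},
\qquad [\Phi]=w^2 .
\end{equation}
Now set
\[
b=\frac{2w}{5(1+t)},
\]
and integrate $|Tv-(1+b\Phi)|^2\ge0$ over $\Omega\setminus B(0,\rho)$. This set has area $\pi(a-t)$, and $Tv=0$ almost everywhere outside $\Omega$. We obtain
\begin{equation}\label{lower}
\frac{E(v)}{16\pi}+a-t\ \ge\ 2w+2bw^2-J,
\qquad J=\int_t^\infty\av{(|1+b\Phi|^2-1)_+}\,ds .
\end{equation}
The quantity $J$ depends on $t$ only.

\medskip
\emph{Step 3: estimate of $J$.} We have $\av{\psi^2}=\pi^2/3-3/2<9/5$. Since $\psi$ and $\sin\theta$ have the same sign,
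\begin{equation}\label{imag}
(\im\Phi)^2\le\frac ts\,\psi^2+\frac{t^2\tau^2}4(r^{-1}-1)^4\sin^2\theta .
\end{equation}
Split $J=J_{\rm in}+J_{\rm out}$ at $s=1$.

For $t<s<1$ we have $\re\Phi\ge0$, so $J_{\rm in}=2bt(L-w)+b^2\int_t^1\av{|\Phi|^2}\,ds$. In this range $(r^{-1}-1)^2\le s^{-1}-1$, and $\av{g^2}\le3/2$. Therefore
\[
\int_t^1\av{|\Phi|^2}\,ds\le\frac{13}8\,t^2\int_t^1(s^{-1}-1)^2ds+\frac95\,tL .
\]
The logarithmic mean satisfies $\rho\le w/L\le(1+t)/2$. Hence $tL\le\rho w$, and
\[
t^2\int_t^1(s^{-1}-1)^2ds=tw(1+t)-2t^2L\le\frac{tw^3}{1+t}\le2w\rho^2(1-\rho)^2\le\frac w2\,\rho(1-\rho).
\]
Also $1+t-\frac95\rho=(1-\rho)^2+\frac15\rho\ge\frac2{\sqrt5}\sqrt\rho\,(1-\rho)\ge\frac{13}{16}\rho(1-\rho)$. These bounds give
\begin{equation}\label{Jin}
J_{\rm in}\le2bt(L-w)+b^2w(1+t).
\end{equation}

For $s>1$, both $(1-s^{-1})^2$ and $(1-r^{-1})^4$ are at most $1-s^{-1}$. Moreover $g^2+\tau^2\sin^2\theta\le2g$. With Eq.~\ref{imag} this yields
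\[
|1+b\Phi|^2-1\le\frac{bt}s\Big\{b\psi^2-2(1-bt)\,g\,(s-1)\Big\}.
\]
Here $bt\le1/10$. Also $g\ge(1+\tau)\sin^2(\theta/2)\ge\frac95\sin^2(\theta/2)$ and $|\psi|\le|\theta|\le\pi|\sin(\theta/2)|$, so that $\av{\psi^4/g}\le\frac59\pi^2\av{\psi^2}<10$. Drop the factor $1/s$ from the positive part and integrate:
\begin{equation}\label{Jout}
J_{\rm out}\le\frac{b^3t}{4(1-bt)}\av{\psi^4/g}\le\frac{25}9\,b^3t\le\frac4{45}\,\frac{w^3}{(1+t)^2}.
\end{equation}

\emph{Step 4: conclusion.} Since $k(k-1)\le2\cdot3^{k-2}$ for $k\ge2$,
\[
w^2-t(L-w)=w-tL=\sum_{k\ge2}\frac{w^k}{k(k-1)}\ge\frac{3w^2}{2(2+t)} .
\]
Together with Eqs.~\ref{Jin} and~\ref{Jout}, this gives
\[
\frac{(1+t)^2}{w^3}\,(2bw^2-J)\ \ge\ \frac{6(1+t)}{5(2+t)}-\frac{4(1+t)}{25}-\frac4{45}\ \ge\ \frac{11}{25}-\frac4{45}=\frac13+\frac4{225}.
\]
The second inequality holds because the first two terms form a concave function of $t$, equal to $11/25$ at $t=0$ and to $12/25$ at $t=1$. Insert this bound and Eq.~\ref{upper} in Eq.~\ref{lower}, multiply by $(1+t)^2$, and use $\frac43(1-t^3)=w(1+t)^2+\frac13w^3$. The result is
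\[
\tfrac43(a^3-1)+(1+t)^2(a-1)\ge\tfrac4{225}\,w^3 .
\]
Hence $a>1$. Then $(1+t)^2(a-1)\le\frac43(a^3-1)$, so $a^3-1\ge w^3/150$. This is Eq.~\ref{stab}.

Finally, $a=1$ forces $\rho\ge1$. The open set $\Omega$ then contains $B(0,1)$ and has the same area, so it equals $B(0,1)$. \hfill$\square$

\subsection*{Limits of densely pinned plates}

Let $\ell(x)=\sqrt{1+|x|}$, $A>0$, and let $j$ be a positive integer. We call a bounded open set $\Omega$ \emph{$(A,j)$-tight} if both of the following hold.
\begin{itemize}
\item[(i)] When $[-j,j]^2$ is divided into closed squares of side $1/j$, those contained in $\Omega$ have total area at most $A$.
\item[(ii)] No disk $B(q,2\ell(q))$ with $q\in\Z^2$ is contained in $\Omega$.
\end{itemize}
Condition (i) limits the free area near the origin. Condition (ii) limits the influence of distant regions.

\begin{lemma}\label{L1}
Let $\Omega_j$ be $(A_j,j)$-tight, with landscape $u_j$, along a sequence $j\to\infty$ with $A_j\to A>0$. After passing to a subsequence, there is an open set $\Omega_\infty$ of area at most $A$ with three properties. Every compact subset of $\Omega_\infty$ lies in $\Omega_j$ for large $j$. Every locally uniform limit of functions $v_j\in H^2_0(\Omega_j)$ vanishes outside $\Omega_\infty$. The $u_j$ converge locally uniformly to a static state on $\Omega_\infty$.
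\end{lemma}

\emph{Proof.} By (ii), the $1$-Lipschitz functions $d_j=\operatorname{dist}(\cdot,\R^2\setminus\Omega_j)$ satisfy $d_j\le4\ell$. A subsequence converges locally uniformly to some $d$. Put $\Omega_\infty=\{d>0\}$. The first two properties follow at once. For large $j$, any given compact subset of $\Omega_\infty$ is covered by squares counted in (i), so $|\Omega_\infty|\le A$.

Next we claim that, with an absolute constant $C$,
\begin{equation}\label{poinc}
\|y/\ell^2\|^2+\|\nabla y/\ell\|^2\le C\,E(y)\qquad\text{for all }y\in H^2_0(\Omega_j).
\end{equation}
Take an equilateral triangle with center $x$ and circumradius $c\,\ell(x)$. Each vertex is within $4\sqrt{1+c}\;\ell(x)$ of a zero of $y$. For a large absolute constant $c$, the disk $B_x=B(x,2c\,\ell(x))$ thus contains three zeros of $y$ that form a nearly equilateral triangle of size comparable to $\ell(x)$. By the Poincar\'e and Sobolev inequalities, there is an affine function $P$ with
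\[
\ell(x)^{-1}\Big(\sup_{B_x}|y-P|+\|\nabla(y-P)\|_{L^2(B_x)}\Big)\le C\,\|\nabla^2y\|_{L^2(B_x)} .
\]
Evaluating at the three zeros shows that $P$ obeys a bound of the same form, and hence so does $y$. On $B_x$ the weight $\ell$ is comparable to $\ell(x)$. Summing over a cover of the plane by such disks with bounded overlap proves Eq.~\ref{poinc}.

We now conjugate the equation by a slowly varying weight, as in Ref.~\cite{Davies}. For $N\ge1$ let $\chi=(1+|x|^2/N^2)^{-2}$, so that $|\nabla^i\ln\chi|\le CN^{-1/2}\ell^{-i}$ for $i=1,2$. Put $y=\chi u_j$. Testing the equation with $\chi y$ gives
\[
\int\nabla^2(y/\chi):\nabla^2(\chi y)=\int\chi^2u_j .
\]
Both $\chi\nabla^2(y/\chi)$ and $\chi^{-1}\nabla^2(\chi y)$ differ from $\nabla^2y$ by at most $CN^{-1/2}(|\nabla y|/\ell+|y|/\ell^2)$. By Eq.~\ref{poinc},
\begin{equation}\label{cacc}
(1-CN^{-1/2})\,E(\chi u_j)\le\int\chi^2u_j .
\end{equation}
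The right side is at most $C\|\ell^2\chi\|\,E(\chi u_j)^{1/2}$, and $\ell^2\chi\in L^2$. So for each large $N$, both $E(\chi u_j)$ and $\|\chi u_j/\ell^2\|$ are bounded in $j$. A subsequence of $u_j$ therefore converges to some $u$, weakly in $H^2_{\rm loc}$ and locally uniformly. The limit vanishes outside $\Omega_\infty$ and solves $\Delta^2u=1$ inside. It also satisfies Eq.~\ref{cacc} for every large $N$, by lower semicontinuity on the left and by weak $L^2$ convergence of $\chi u_j/\ell^2$ on the right.

On any square of area $2A$, the function $\chi u$ and its gradient vanish on at least half of the area. Applying Poincar\'e's inequality twice on each square of a tiling gives $\|\chi u\|_{H^2}^2\le C_AE(\chi u)$. Since $\int\chi^2u\le\sqrt A\,\|\chi u\|$, Eq.~\ref{cacc} bounds $\chi u$ in $H^2$ independently of $N$. Letting $N\to\infty$ gives $u\in H^2(\R^2)$ and $E(u)\le\int u$. \hfill$\square$

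\begin{lemma}\label{L2}
Fix $\delta,\eps\in(0,1)$ and $N\ge1$. The following statements hold for all sufficiently large $j$.
\begin{itemize}
\item[(a)] If $\Omega$ is $((1-\delta)\pi,j)$-tight, then $u(x)<1/64$ for $|x|\le1$.
\item[(b)] If $\Omega$ is $((1-\delta)\pi,j)$-tight, then $E(v)\ge(1+\delta)\gamma^4\|v\|^2$ for every $v\in H_0^2(\Omega)$ supported in $[-N,N]^2$.
\item[(c)] If $\Omega$ is $(\pi+1/j,j)$-tight and contains $B(0,1)$, then $u$ has a local maximum in $B(0,1/2)$ of height at least $(1-\delta)^2/64$.
\item[(d)] If $\Omega$ is $(\pi+1/j,j)$-tight, then every point $x$ with $|x|\le1$ and $u(x)\ge1/64$ is $\eps$-resonant.
\end{itemize}
The threshold for $j$ in (d) depends only on $\eps$.
\end{lemma}

\emph{Proof.} In each case, suppose that there are counterexamples $\Omega_j$ with $j\to\infty$, and apply Lemma~\ref{L1}.

(a) The limit has $\max u\ge1/64$ and $|\Omega_\infty|<\pi$. This contradicts Theorem~\ref{T1} for static states.

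(b) Normalize the offending functions by $\|v_j\|=1$. A subsequence converges uniformly, and weakly in $H^2$, to a function $v$ that vanishes outside $\Omega_\infty$. It has $\|v\|=1$ and $E(v)\le(1+\delta)\gamma^4$. But Eq.~\ref{known} gives $E(v)\ge(1-\delta)^{-2}\gamma^4$, which is larger.

(c) Here $d\ge1-|x|$, so $\Omega_\infty$ contains $B(0,1)$, and equals it by the area bound. Hence $u=(1-|x|^2)_+^2/64$. For large $j$, the maximum of $u_j$ over $|x|\le1/2$ is attained in the interior, and it tends to $1/64$. So $\Omega_j$ is not a counterexample.

(d) We may assume that the offending points $x_j$ converge to some $x$. Then $u(x)\ge1/64$ and $|\Omega_\infty|\le\pi$. Theorem~\ref{T1} forces $u(x)=\max|u|=1/64$ and $\Omega_\infty=B(x,1)$. So $R_j=(64u_j(x_j))^{1/4}\to1$, and $B(x_j,(1-\eps)R_j)\subset\Omega_j$ for large $j$.

For $F\in L^2(\R^2)$, let $K_jF\in H^2_0(\Omega_j)$ solve $\Delta^2v+v=F$ in $\Omega_j$, and define $K$ in the same way on $B(x,1)$. The sequence $K_jF$ is bounded in $H^2$. Each weak limit point vanishes outside $B(x,1)$ and solves the equation inside, so it equals $KF$. The convergence is strong, because
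\[
E(K_jF)+\|K_jF\|^2=\int F\,K_jF\ \longrightarrow\ \int F\,KF=E(KF)+\|KF\|^2 .
\]
Let $\varphi_j$ be a mode of $B(x_j,R_j)$ that violates Eq.~\ref{res}. The modes of the unit disk with $\mu\le1/\eps$ span a finite-dimensional space. Along a subsequence, $\mu$ is therefore fixed and $\varphi_j$ converges in $L^2$ to a mode of $B(x,1)$. As $K_j$ has norm at most one, $\|K_j\varphi_j-(1+\mu^2)^{-1}\varphi_j\|\to0$. Now $K_j$ is self-adjoint, multiplies $W_k$ by $(1+\omega_k^2)^{-1}$, and vanishes on the orthogonal complement of all the modes. Since $\mu/R_j^2\to\mu$, the sum in Eq.~\ref{res} tends to $1$. This is a contradiction. \hfill$\square$

\subsection*{Counting peaks and modes}

The list of peaks is well defined. Indeed, $u$ is analytic in $\Omega$, so it has finitely many critical values on each compact set $\{u\ge M\}$ with $M>0$~\cite{Soucek}. By construction, every positive local maximum lies within $n^{-1/2}$ of a listed peak that is at least as high.

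We shall take $\eta<1$, so we may assume $n\ge1$. Constants may depend on $D$, but not on $n$. Define the nonincreasing sequences
\[
X_k=8n\sqrt{M_k},\qquad Y_k=\gamma^2n/\omega_k,\qquad\text{so that}\qquad
\omega_k\sqrt{M_k}=\frac{\gamma^2}8\,\frac{X_k}{Y_k}.
\]
For an integer $m\ge1$, consider the dilated plate $\Omega^m=\sqrt{n/m}\;\Omega$. Its pins have intensity $m$, and its listed peaks are more than $m^{-1/2}$ apart. Its $k$-th peak has height at least $1/64$ exactly when $X_k\ge m$. Its $k$-th frequency is at most $\gamma^2$ exactly when $Y_k\ge m$.

\medskip
\emph{Exceptional sites.} A \emph{site} is a point $q\in\Z^2$ within distance $j$ of $\sqrt{n/m}\,D$. There are at most $C_jn$ sites. For $A\le4\pi$, let $Z_m(A,j)$ be the number of sites $q$ for which $\Omega^m-q$ is not $(A,j)$-tight. At a given site, condition (i) fails with probability at most $2^{4j^4}e^{-Am}$, by a union bound over families of squares. Condition (ii) fails with probability at most $\sum_{q'\in\Z^2}e^{-4\pi m(1+|q'|)}\le Ce^{-4\pi m}$. Hence $Z_m(A,j)$ has mean at most $C_j'\,n\,e^{-Am}$. For fixed $A$, $j$ and $\zeta>0$, Markov's inequality and a sum over $m$ show that
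\begin{equation}\label{markov}
m^2Z_m(A,j)\le n\,e^{-(A-\zeta)m}\qquad\text{for all }m\ge m_0,
\end{equation}
with a probability that tends to one as $m_0\to\infty$, uniformly in $n$. We use Eq.~\ref{markov} for three choices of $(A,j,\zeta)$, together with Eq.~\ref{free} below. We take $m_0$ so large that these four events hold together with probability at least $1-\eps$, and we increase it when needed to absorb constants.

\medskip
\emph{Upper bounds.} Fix $\delta\in(0,1/4)$. We use the standard IMS localization. For an integer $N$, take smooth functions $\chi_q$, $q\in N\Z^2$, supported in $q+(-N,N)^2$, with $\sum_q\chi_q^2=1$ and $|\nabla^i\chi_q|\le CN^{-i}$ for $i=1,2$. Let $\mathcal V$ be the span of the modes of $\Omega^m$ with frequency at most $\gamma^2$. For $v\in\mathcal V$, the product rule and $\|\nabla v\|^2\le\|v\|E(v)^{1/2}$ give
\begin{equation}\label{IMS}
\sum_qE(\chi_qv)\le(\gamma^4+C/N)\,\|v\|^2 .
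\end{equation}
Fix $N$ with $C/N<\delta\gamma^4$. Then fix $j\ge2N$ so that Lemma~\ref{L2} applies, and write $Z=Z_m((1-\delta)\pi,j)$.

At each site $q\in N\Z^2$ counted in $Z$, require $\chi_qv$ to be orthogonal to those modes of the clamped square $q+(-N,N)^2$ that have $\omega^2<(1+\delta)\gamma^4$. These are at most $C_NZ$ linear conditions on $v$. Together with Lemma~\ref{L2}(b), they give $E(\chi_qv)\ge(1+\delta)\gamma^4\|\chi_qv\|^2$ for every $q$. By Eq.~\ref{IMS} this forces $v=0$. Thus $\dim\mathcal V\le C_NZ$.

By Lemma~\ref{L2}(a), each peak of $\Omega^m$ of height at least $1/64$ lies within distance $1$ of a site counted in $Z$. Each site accounts for at most $Cm$ listed peaks. Equation~\ref{markov} with $\zeta=\delta\pi$ now gives
\begin{equation}\label{up}
\#\{k:X_k\ge m\},\quad\#\{k:Y_k\ge m\}\ \le\ n\,e^{-(1-2\delta)\pi m}\qquad\text{for all }m\ge m_0 .
\end{equation}

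\emph{Lower bounds.} Consider the integers $m\ge m_0$ with $n\,e^{-(1+\delta)\pi m}\ge1$. For these, $n/m$ is large. Since $D$ contains a square, $\sqrt{n/m}\,D$ contains at least $2cn/m$ disks $B(q,1)$ with $q\in4\Z^2$, where $c=c(D)>0$. The number $S_m$ of these disks that contain no pin is binomial, with mean at least $2c(n/m)e^{-\pi m}\ge2c\,e^{\delta\pi m}/m$. By Chebyshev's inequality, it falls below half of its mean with probability at most $Cm\,e^{-\delta\pi m}$. So, with a probability that tends to one as $m_0\to\infty$, uniformly in $n$,
\begin{equation}\label{free}
S_m\ge c\,(n/m)\,e^{-\pi m}\qquad\text{for all such }m .
\end{equation}
The fundamental modes of the pin-free disks are trial functions with disjoint supports. By the min--max principle, $\#\{k:Y_k\ge m\}\ge S_m$.

Equation~\ref{markov} with $A=\pi+1/j$ and $\zeta=1/(2j)$ gives $Z_m(\pi+1/j,j)\le S_m/2$. So Lemma~\ref{L2}(c) applies to at least $S_m/2$ of the pin-free disks. Each of them yields a listed peak of height at least $(1-\delta)^2/64$ within distance $3/2$ of its center. These peaks are distinct, because the centers are at least $4$ apart. Therefore, for the same values of $m$,
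\begin{equation}\label{down}
\#\{k:X_k\ge(1-\delta)m\},\quad\#\{k:Y_k\ge m\}\ \ge\ S_m/2\ \ge\ n\,e^{-(1+\delta)\pi m}.
\end{equation}

\emph{Proof of Theorem~\ref{T2}.} Let $1\le k\le\eta n$, and put
\[
\Lambda=\ln\frac nk\ge\ln\frac1\eta,\qquad
m_-=\Big\lfloor\frac\Lambda{(1+\delta)\pi}\Big\rfloor,\qquad
m_+=\Big\lfloor\frac\Lambda{(1-2\delta)\pi}\Big\rfloor+1 .
\]
For small $\eta$, both integers are at least $m_0$. The last member of Eq.~\ref{down} at $m_-$ is at least $k$. The right side of Eq.~\ref{up} at $m_+$ is less than $k$. So the $k$-th peak exists, and
\begin{equation}\label{sandwich}
(1-\delta)\,m_-\le X_k<m_+,\qquad (1-\delta)\,m_-\le Y_k<m_+ .
\end{equation}
Taking first $\delta$ and then $\eta$ small makes $\pi X_k/\Lambda$ and $\pi Y_k/\Lambda$ as close to $1$ as we wish, uniformly in $k$. This proves Eqs.~\ref{law} and~\ref{each}. \hfill$\square$

\medskip
\emph{Proof of Theorem~\ref{T3}.} Before choosing $\delta$, fix $j'=j'(\eps)$ for which Lemma~\ref{L2}(d) holds. Then take $\delta$ so small that, in addition,
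\[
\sigma=\Big(1+\frac1{2\pi j'}\Big)(1-3\delta)-1>0 .
\]
For $k\le\eta n$ let $m=\lfloor X_k\rfloor$. If $\eta$ is small, Eq.~\ref{sandwich} gives $m\ge(1-3\delta)\Lambda/\pi\ge m_0$. In $\Omega^m$, each of the first $k$ peaks has height at least $1/64$. Being $\eps$-resonant is invariant under translations and dilations. By Lemma~\ref{L2}(d), any of these peaks that is not $\eps$-resonant lies within distance $1$ of a site counted in $Z_m(\pi+1/j',j')$. By Eq.~\ref{markov} with $\zeta=1/(2j')$, the number of such peaks is at most
\[
Cm\,Z_m(\pi+1/j',j')\le n\,e^{-(\pi+1/(2j'))m}\le n\,e^{-(1+\sigma)\Lambda}\le\eta^\sigma k .
\]
This is at most $\eps k$ for small $\eta$. \hfill$\square$

\end{document}
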